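\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}

\title{How far the square of a bipartite graph can be from chromatic-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Joining every two vertices at distance two in a graph $G$ produces its square $G^2$. Kim and Park proved that the list chromatic number $\chi_\ell(G^2)$ can exceed the chromatic number $\chi(G^2)$ by an arbitrarily large amount even if $G$ is bipartite. In their examples the degrees in both partite sets grow with the gap.

We strengthen their theorem in two ways and bound the gap from above. Write $k=\chi(G^2)$. There are bipartite graphs with gap $\Omega(\sqrt{k}/\log k)$ in which one partite set has maximum degree $3$. This degree is the least possible unless the List Edge Coloring Conjecture is false. There are also bipartite graphs with $\chi_\ell(G^2)\ge(1-o(1))k\ln k$. In the other direction, every graph satisfies $\chi_\ell(G^2)=O(k^{3/2}\sqrt{\log k})$, which answers Noel's question of whether a bound $o(k^2)$ holds. The last result follows from the inequality $\chi_\ell(H)=O(\sqrt{\chi(H)\Delta\log\Delta})$, which we prove for all graphs $H$ of maximum degree $\Delta$. For bipartite $H$ it replaces the known bound $O(\Delta/\log\Delta)$ by $O(\sqrt{\Delta\log\Delta})$.
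\end{abstract}

\noindent
{\bf Keywords:} Square of a graph, list chromatic number, chromatic-choosable, bipartite graph

\noindent
{\bf 2020 Mathematics Subject Classification: 05C15}

\section{Introduction}

All graphs are finite and simple. A coloring is {\em proper} if the ends of every edge get different colors, and the {\em chromatic number} $\chi(H)$ is the smallest number of colors in a proper coloring of $H$. We call $H$ {\em $k$-choosable} if, whenever each vertex $v$ is given a list $L(v)$ of $k$ colors, some proper coloring takes the color of each $v$ from $L(v)$. The smallest such $k$ is the {\em list chromatic number} $\chi_\ell(H)$, and $H$ is {\em chromatic-choosable} when $\chi_\ell(H)=\chi(H)$. The {\em square} $G^2$ arises from $G$ by joining all pairs of vertices at distance two. We write $K_{n*m}$ for the complete multipartite graph with $m$ parts of size $n$.

Kostochka and Woodall \cite{KW} conjectured that all squares are chromatic-choosable. Kim and Park \cite{KP1} refuted this with graphs whose squares are $K_{n*(2n-1)}$, and further counterexamples appear in \cite{KKP,KPRY}. In \cite{KP2}, Kim and Park turned to bipartite graphs. For each prime $n\ge3$ they found a bipartite $G$ with
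\[
\chi(G^2)\le n^2+2n-1\qquad\text{and}\qquad \chi_\ell(G^2)-\chi(G^2)>n^2-6n+3,
\]
in which the vertices of one partite set have degree $2n-1$. They asked how small this degree can be in a counterexample. Hasanvand \cite{Has} found cubic bipartite counterexamples. Noel \cite{Noel26} recently reached degree $2$ by disproving the List Total Coloring Conjecture; see also \cite{CGMN}. The examples in \cite{Noel26,CGMN} have gap one, and the gap is bounded for cubic graphs. As far as we know, no family with unbounded gap and bounded degrees in one partite set has been given.

The possible size of the gap is also open. Put $k=\chi(G^2)$. Alon's asymptotic formula for $\chi_\ell(K_{n*m})$ \cite{Alon92,Alon20} gives $\chi_\ell(G^2)=(1+o(1))k\ln k$ for the graphs of \cite{KP1}, and $(\frac12+o(1))k\ln k$ for the bipartite graphs of \cite{KP2}. Kwon observed that $\chi_\ell(G^2)<k^2$ for $k\ge 2$ (see \cite{KPRY}). Noel \cite{Noel13} asked whether $o(k^2)$ is an upper bound, and whether even $O(k\log k)$ is; see also the survey \cite{Survey}.

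The upper bound belongs to the wider problem of bounding $\chi_\ell(H)$ in terms of $\chi(H)$ and the maximum degree $\Delta$. For bipartite $H$, Alon and Krivelevich \cite{AK} conjectured that $\chi_\ell(H)=O(\log\Delta)$. Yu and Yu \cite{YY} recently disproved this with a lower bound of order $(\log\Delta)^2/(\log\log\Delta)^3$. The best upper bounds we know of have order $\Delta/\log\Delta$; see \cite{BMS} and the account in \cite{YY}.

In Section~\ref{sec:con} we construct bipartite graphs with gap $\Omega(\sqrt k/\log k)$ in which one partite set has maximum degree $3$ (Theorem~\ref{thm:three}). We then construct bipartite graphs with $\chi_\ell(G^2)\ge(1-o(1))k\ln k$ (Theorem~\ref{thm:large}), matching the bound known for general graphs. Section~\ref{sec:up} contains our main result: every graph $H$ of maximum degree $\Delta\ge2$ satisfies
\[
\chi_\ell(H)=O\bigl(\sqrt{\chi(H)\,\Delta\log\Delta}\,\bigr)
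\]
(Theorem~\ref{thm:general}). Hence $\chi_\ell(G^2)=O(k^{3/2}\sqrt{\log k})$ for every $G$ (Theorem~\ref{thm:square}). This answers Noel's first question. We do not settle his second question.

\section{Construction}\label{sec:con}

We write $[n]=\{1,\ldots,n\}$. The first construction rests on the following observation. If two adjacent cliques of size $t$ share one list of slightly more than $2t$ colors, then the colors on one clique almost determine the colors on the other. A binary tree of such cliques therefore carries one set of colors, with a small error, to many leaves. At each leaf we test this set against a row of a Hadamard matrix.

Fix an integer $d\ge1$ and put
\[
q=2^d,\qquad g=\Bigl\lfloor\frac{\sqrt q}{8d+15}\Bigr\rfloor,\qquad t=\frac q2-g,\qquad D=2d+2.
\]
Let $M$ be the Sylvester Hadamard matrix of order $q$. Its entries are $\pm1$, its rows are orthogonal, and its first row is all ones. For $2\le i\le q$ let $B_i^{\pm}=\{j\in[q]:M_{ij}=\pm1\}$. Let $\mathcal B$ be the family of these $2q-2$ sets, each of which has size $q/2$.

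\begin{construction}\label{con:three}\rm
We define an auxiliary graph $F$ and then the graph $G$.

\medskip\noindent{\bf Step 1:} Take disjoint complete binary trees $T_1$ and $T_2$ of depth $D$, with roots $o_1$ and $o_2$. Each has $4q^2\ge|\mathcal B|^2$ leaves.

\medskip\noindent{\bf Step 2:} For each $(B_1,B_2)\in\mathcal B\times\mathcal B$, add a vertex $z_{B_1,B_2}$ and join it to one leaf of $T_1$ and one leaf of $T_2$, using no leaf twice. The resulting graph $F$ is bipartite and has maximum degree $3$.

\medskip\noindent{\bf Step 3:} Let $G$ have partite sets $X=V(F)\times[t]$ and $Y=E(F)$, where $(x,i)$ is adjacent to $e$ if $x$ is an end of $e$. We call the vertices $(x,i)$ the {\em copies} of $x$.
\end{construction}

Every vertex of $X$ has degree at most $3$ in $G$. Distinct vertices $(x,i)$ and $(x',i')$ are adjacent in $G^2$ exactly when $x=x'$ or $xx'\in E(F)$.

\begin{lemma}\label{lem:chi}
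The graph $G$ of Construction~\ref{con:three} satisfies $2t+1\le\chi(G^2)\le2t+3$.
\end{lemma}

\begin{proof}
A vertex of $Y$ and its $2t$ neighbors form a clique in $G^2$. Since $F$ is bipartite, $G^2[X]$ is $2t$-colorable. The graph $G^2[Y]$ is the line graph of $F$, so it is $3$-colorable by K\H{o}nig's theorem.
\end{proof}

The next lemma is the classical discrepancy bound for Hadamard matrices (see \cite{AS}).

\begin{lemma}\label{lem:had}
If $S\subseteq[q]$ and $|S|=q/2$, then $|S\cap B|\ge(q+\sqrt q)/4$ for some $B\in\mathcal B$.
\end{lemma}

\begin{proof}
Let $s$ be the vector that is $1$ on $S$ and $-1$ elsewhere. Then $\|Ms\|^2=q^2$ and $(Ms)_1=0$, so $|(Ms)_i|\ge\sqrt q$ for some $i\ge2$. Now use $(Ms)_i=4|S\cap B_i^+|-q=q-4|S\cap B_i^-|$.
\end{proof}

\begin{lemma}\label{lem:notq}
For the graph $G$ of Construction~\ref{con:three}, $G^2[X]$ is not $q$-choosable.
\end{lemma}

\begin{proof}
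For $a\in\{1,2\}$, give the list $\{a\}\times[q]$ to all copies of vertices of $T_a$. Give the list $(\{1\}\times B_1)\cup(\{2\}\times B_2)$ to the copies of $z_{B_1,B_2}$. All lists have size $q$. Suppose that $G^2[X]$ is properly colored from them. For $x\in V(T_a)$, let $\{a\}\times S(x)$ be the set of $t$ colors on the copies of $x$.

If $xx'x''$ is a path in $T_a$, then $S(x)$ and $S(x'')$ are $t$-subsets of $[q]\setminus S(x')$, a set of size $t+2g$. Hence $|S(x)\setminus S(x'')|\le2g$. As $D$ is even, $|S(o_a)\setminus S(y)|\le gD$ for every leaf $y$ of $T_a$.

Add $g$ elements to $S(o_a)$ and apply Lemma~\ref{lem:had}. We obtain $B_a\in\mathcal B$ such that every leaf $y$ of $T_a$ satisfies
\[
|S(y)\cap B_a|\ge\frac{q+\sqrt q}{4}-g(D+1).
\]
The copies of $z_{B_1,B_2}$ are adjacent in $G^2$ to all copies of a leaf of $T_1$ and of a leaf of $T_2$. So the number of colors available to them is at most
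\[
\frac q2-\frac{\sqrt q}2+2g(D+1)=t+g(4d+7)-\frac{\sqrt q}2<t.
\]
This is impossible, because these $t$ copies form a clique.
\end{proof}

Lemmas~\ref{lem:chi} and~\ref{lem:notq} give $\chi_\ell(G^2)-\chi(G^2)\ge(q+1)-(2t+3)=2g-2$, and so we have the following theorem.

\begin{theorem}\label{thm:three}
For every $d\ge1$ there is a bipartite graph $G$, with all degrees in one partite set at most $3$, such that $k=\chi(G^2)=(1+o(1))2^d$ and
\[
\chi_\ell(G^2)-\chi(G^2)\ge2\Bigl\lfloor\frac{2^{d/2}}{8d+15}\Bigr\rfloor-2 .
\]
In particular, the gap is $\Omega(\sqrt k/\log k)$ as $d\to\infty$.
\end{theorem}

\begin{remark}\rm
The List Edge Coloring Conjecture says that line graphs of multigraphs are chromatic-choosable. If it holds, then $3$ cannot be replaced by $2$ in Theorem~\ref{thm:three}, by the following well-known argument (see \cite{Noel26}). Let $G$ have partite sets $X$ and $Y$, with all degrees in $X$ at most $2$, and take lists of size $\chi(G^2)+2$. Color $G^2[Y]$ greedily. Each vertex of $X$ loses at most two colors, and $G^2[X]$ is the line graph of a multigraph. So the conjecture implies that the gap is at most $2$.
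\end{remark}

We now make the gap as large as we can. As in \cite{KP2}, we place a complete multipartite graph in $G^2$. We use random permutations instead of Latin squares, as is usual for covering arrays, and this allows much larger parts.

\begin{construction}\label{con:large}\rm
Let $n,m\ge2$ and $r\ge2n\ln(nm)$ be integers. Take disjoint $n$-sets $P_1,\ldots,P_m$ with union $P$, and new vertices forming the sets $Q_i=\{w_{i,1},\ldots,w_{i,n}\}$ for $i\in[r]$. Choose bijections $\pi_{i,j}:[n]\to P_j$, for $i\in[r]$ and $j\in[m]$, independently and uniformly at random. Let $G$ be the bipartite graph in which $w_{i,a}$ is adjacent to $\pi_{i,1}(a),\ldots,\pi_{i,m}(a)$.
\end{construction}

\begin{lemma}\label{lem:cover}
In Construction~\ref{con:large}, every vertex of $P$ has degree $r$, and $\chi(G^2)\le m+r$. With positive probability, $G^2[P]\cong K_{n*m}$.
\end{lemma}

\begin{proof}
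The edges between $Q_i$ and $P_j$ form a perfect matching. This gives the degrees and shows that all sets $P_j$ and $Q_i$ are independent in $G^2$. Two vertices from different sets $P_j$ have a common neighbor in $Q_i$ with probability $1/n$, independently for different $i$. So the probability that some such pair has no common neighbor is at most $\binom{nm}2e^{-r/n}<1$.
\end{proof}

The following bound is contained in Alon's results \cite{Alon92,Alon20}. We include a short proof for the range we need.

\begin{lemma}\label{lem:alon}
If $m\ge n$ and $n\to\infty$, then $\chi_\ell(K_{n*m})\ge(1-o(1))m\ln n$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and let $n$ be large. Put $\lambda=\lfloor\ln n\rfloor$, $b=\lambda^3+\lambda^2$ and $\tau=\lfloor(1-\varepsilon)\lambda^2\rfloor$. A uniformly random $\lambda^2$-subset of $[b]$ misses a given $\tau$-set with probability at least
\[
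(1-\tau/\lambda^3)^{\lambda^2}\ge\exp(-\tau/\lambda-\tau^2/\lambda^4)\ge n^{\varepsilon-1}/e.
\]
Since $b^\tau\exp(-n^\varepsilon/e)<1$, there are $\lambda^2$-subsets $E_1,\ldots,E_n$ of $[b]$ such that no set of at most $\tau$ elements meets all of them.

Let $s=\lfloor m\tau/b\rfloor$, and give the $i$th vertex of each part the list $E_i\times[s]$. A proper coloring would use more than $\tau$ colors on each part, and different colors on different parts. But there are only $bs\le m\tau$ colors. Thus $\chi_\ell(K_{n*m})>\lambda^2s=(1-\varepsilon-o(1))m\ln n$.
\end{proof}

\begin{theorem}\label{thm:large}
For every large $k$ there is a bipartite graph $G$ with $\chi(G^2)\le k$ and
\[
\chi_\ell(G^2)-\chi(G^2)\ge(1-o(1))k\ln k.
\]
\end{theorem}

\begin{proof}
Take $n=\lfloor k/(\ln k)^2\rfloor$, $r=\lceil4n\ln k\rceil$ and $m=k-r$. Then $r\ge2n\ln(nm)$, $m=(1-o(1))k$ and $\ln n=(1-o(1))\ln k$. Apply Lemmas~\ref{lem:cover} and~\ref{lem:alon}.
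\end{proof}

\begin{remark}\rm
Kierstead \cite{Kier} proved that $\chi_\ell(K_{3*m})=\lceil(4m-1)/3\rceil$. So Construction~\ref{con:large} with $n=3$ has gap $(\frac13-o(1))k$ while one partite set has degrees $O(\log k)$. In \cite{KP2}, a linear gap is obtained with degrees of order $\sqrt k$.
\end{remark}

\section{Upper bound}\label{sec:up}

We color the classes of an optimal coloring of a graph $H$ one after another. The task is to color an independent set so that no vertex loses many colors from its list. Restricting the independent set to a random palette, as in \cite{Alon92}, does this for most vertices. To do it for all vertices we use many palettes, in three steps.

\medskip\noindent{\bf Step 1:} Give each vertex a small collection of palettes, so that any two vertices at distance at most $R$ share a constant fraction of their collections.

\medskip\noindent{\bf Step 2:} Average the indicator vectors of these collections, so that adjacent vertices get almost the same vector.

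\medskip\noindent{\bf Step 3:} Let each vertex of the independent set use a random palette on which its vector is large. For each of its neighbors, this is likely to be one of the few palettes on which the vector of that neighbor is also large.

\medskip
Step 1 uses iterative reweighting, familiar from \cite{Welzl}, together with the usual deletion of vertices of small degree. Step 2 uses nearest points of convex sets and an average over radii, both standard tools in metric geometry.

Until Lemma~\ref{lem:class} is proved, we fix the following data. The graph $H$ has maximum degree at most $\Delta$, where $\Delta\ge2$. The numbers $R\ge1$ and $\ell\ge3$ are integers. Each vertex $v$ has a list $L(v)$ of size $2\ell$ and a sublist $A(v)\subseteq L(v)$ of size at least $\ell$. Let $B_\rho(v)$ be the set of vertices at distance at most $\rho$ from $v$ in $H$. We call $x$ and $y$ {\em close} if $y\in B_R(x)$; this includes the case $x=y$. Put
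\[
T=\lceil(R+1)\log_2\Delta\rceil,\qquad\text{so that}\qquad|B_R(v)|\le\Delta^{R+1}\le2^T.
\]

\begin{lemma}\label{lem:palette}
There are sets of colors $C_1,\ldots,C_N$ and sets $\Phi(x)\subseteq[N]$, for $x\in V(H)$, with the following properties.
\begin{itemize}
\item[\rm(1)] If $i\in\Phi(x)$, then $C_i\cap A(x)\ne\emptyset$.
\item[\rm(2)] For every $x$, we have $|\Phi(x)|\le12T$.
\item[\rm(3)] If $x$ and $y$ are close, then $|\Phi(x)\cap\Phi(y)|\ge T$.
\item[\rm(4)] If $x$ and $y$ are close, then $\sum_{i\in\Phi(x)}|C_i\cap L(y)|\le157T$.
\end{itemize}
\end{lemma}

\begin{proof}
We start with all $\Phi(x)$ empty and add one palette at a time. At any stage, for each ordered pair $(x,y)$ let
\[
w(x,y)=\begin{cases}2^{-|\Phi(x)\cap\Phi(y)|}&\text{if $x,y$ are close and }|\Phi(x)\cap\Phi(y)|<T,\\ 0&\text{otherwise.}\end{cases}
\]
Note that $w$ is symmetric. Put $W(x)=\sum_yw(x,y)$ and $W=\sum_xW(x)$. Also put
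\[
\sigma(x,y)=\sum_{i\in\Phi(x)}|C_i\cap L(y)|,\qquad Z(x)=\sum_{y\in B_R(x)}2^{\sigma(x,y)}.
\]
We stop when $W=0$. Then (3) holds.

Suppose that $W>0$. Form a set $C$ by taking each color independently with probability $3/\ell$. Call a vertex $x$ {\em bad} if
\[
C\cap A(x)=\emptyset\qquad\text{or}\qquad\sum_{y\in B_R(x)}2^{\sigma(x,y)+|C\cap L(y)|}>2^{13}Z(x).
\]
The first event has probability at most $e^{-3}<1/20$. The expectation of $2^{|C\cap L(y)|}$ is $(1+3/\ell)^{2\ell}\le e^6$, so by Markov's inequality the second event has probability at most $e^6/2^{13}<1/20$. We can therefore fix $C$ so that the sum of $W(x)$ over the bad vertices is at most $W/10$.

Let $U$ consist of the vertices $x$ that are not bad and have $W(x)>0$. By the symmetry of $w$,
\[
\sum_{x,y\in U}w(x,y)\ge\tfrac45W.
\]
As long as some $x\in U$ has $\sum_{y\in U}w(x,y)<W(x)/4$, delete such an $x$ from $U$. This decreases the displayed sum by less than $W(x)/2$, so all the deletions together decrease it by at most $W/2$. Thus we end with a nonempty set $U$ such that
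\begin{equation}\label{eq:core}
\sum_{y\in U}w(x,y)\ge W(x)/4\qquad\text{for all }x\in U.
\end{equation}
Take $C$ as the next palette, and add its index to $\Phi(x)$ for each $x\in U$. This preserves (1).

No weight increases in this step, and $w(x,y)$ is at least halved when $x,y\in U$. By \eqref{eq:core}, the new value of $W(x)$ is at most $7/8$ of the old one for every $x\in U$. Initially $W(x)\le2^T$, and $W(x)>2^{-T}$ whenever $W(x)$ is positive. So if $x$ receives a $j$th index, then $(7/8)^{j-1}2^T>2^{-T}$. Since $(7/8)^6<1/2$, this gives $j\le12T$. Hence (2) holds, and the process terminates.

Finally, $Z(x)$ starts at most $2^T$. It changes only when $x$ receives an index, and then it grows by a factor of at most $2^{13}$. So at the end $Z(x)\le2^{T+13\cdot12T}=2^{157T}$, which implies (4).
\end{proof}

Fix sets as in Lemma~\ref{lem:palette}, and let $\phi(x)\in\{0,1\}^N$ be the indicator vector of $\Phi(x)$. All norms below are Euclidean.

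\begin{lemma}\label{lem:smooth}
For each vertex $v$ there is a convex combination $z(v)$ of the vectors $\phi(x)$, $x\in B_R(v)$, such that
\[
\|z(u)-z(v)\|^2\le72T/R\qquad\text{for every edge }uv.
\]
\end{lemma}

\begin{proof}
For $0\le\rho\le R$, let $\mathcal K_\rho(v)$ be the convex hull of $\{\phi(x):x\in B_\rho(v)\}$. Let $z_\rho(v)$ be its point of smallest norm, and put $n_\rho(v)=\|z_\rho(v)\|^2$. By (2) of Lemma~\ref{lem:palette}, $n_\rho(v)\le12T$. Put $n_{-1}(v)=12T$. Every $p\in\mathcal K_\rho(v)$ satisfies $\langle p-z_\rho(v),z_\rho(v)\rangle\ge0$ by minimality, and therefore
\begin{equation}\label{eq:proj}
\|p-z_\rho(v)\|^2\le\|p\|^2-n_\rho(v).
\end{equation}
We define $z(v)=\frac1R\sum_{\rho=0}^{R-1}z_\rho(v)$.

Let $uv$ be an edge and let $0\le\rho\le R-1$. Since $B_\rho(u)\subseteq B_{\rho+1}(v)$, we have $z_\rho(u)\in\mathcal K_{\rho+1}(v)$. Also $n_\rho(u)\le n_{\rho-1}(v)$; this is clear for $\rho=0$, and otherwise it follows from $B_{\rho-1}(v)\subseteq B_\rho(u)$. So \eqref{eq:proj} gives
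\[
\|z_\rho(u)-z_{\rho+1}(v)\|^2\le n_{\rho-1}(v)-n_{\rho+1}(v).
\]
Summed over $\rho$, the right side telescopes to at most $24T$. By \eqref{eq:proj} again, $\|z_0(v)-z_R(v)\|^2\le12T$. Now
\[
R\bigl(z(u)-z(v)\bigr)=\sum_{\rho=0}^{R-1}\bigl(z_\rho(u)-z_{\rho+1}(v)\bigr)+\bigl(z_R(v)-z_0(v)\bigr).
\]
By the Cauchy--Schwarz inequality, this vector has norm at most $\sqrt{24TR}+\sqrt{12T}\le(1+\sqrt2)\sqrt{12TR}$. The lemma follows because $(1+\sqrt2)^2<6$.
\end{proof}

We will use the Lov\'asz Local Lemma in the following form (see \cite{AS}). Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $m$ of the others. If $ep(m+1)\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{lem:class}
Let $I\subseteq V(H)$, and write $d_I(v)=|N(v)\cap I|$. One can choose colors $\varphi(u)\in A(u)$, for $u\in I$, so that every vertex $v$ satisfies
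\[
\bigl|L(v)\cap\{\varphi(u):u\in N(v)\cap I\}\bigr|\le10^6\Bigl(T+\frac{d_I(v)}R\Bigr).
\]
\end{lemma}

\begin{proof}
Let $z_{(i)}(v)\in[0,1]$ be the $i$th coordinate of the vector $z(v)$ from Lemma~\ref{lem:smooth}. Define
\[
\Phi^-(v)=\{i\in\Phi(v):z_{(i)}(v)\ge\tfrac1{24}\},\qquad
\Phi^+(v)=\{i\in[N]:z_{(i)}(v)\ge\tfrac1{48}\}.
\]
As $z(v)$ is a convex combination of vectors $\phi(x)$ with $x$ close to $v$, properties (3) and (4) of Lemma~\ref{lem:palette} give
\[
\sum_{i\in\Phi(v)}z_{(i)}(v)\ge T\qquad\text{and}\qquad\sum_{i=1}^Nz_{(i)}(v)\,|C_i\cap L(v)|\le157T.
\]
The indices outside $\Phi^-(v)$ contribute at most $12T/24$ to the first sum. Hence
\begin{equation}\label{eq:sizes}
|\Phi^-(v)|\ge T/2\qquad\text{and}\qquad\sum_{i\in\Phi^+(v)}|C_i\cap L(v)|\le48\cdot157T=7536T.
\end{equation}
For an edge $uv$, each index in $\Phi^-(u)\setminus\Phi^+(v)$ contributes at least $48^{-2}$ to $\|z(u)-z(v)\|^2$. So Lemma~\ref{lem:smooth} gives
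\begin{equation}\label{eq:foreign}
|\Phi^-(u)\setminus\Phi^+(v)|\le48^2\cdot72T/R.
\end{equation}

Let each $u\in I$ choose $i(u)\in\Phi^-(u)$ uniformly and independently. Let $\varphi(u)$ be any color of $C_{i(u)}\cap A(u)$, which is nonempty by (1) of Lemma~\ref{lem:palette}. For a vertex $v$, let $Y_v$ be the number of $u\in N(v)\cap I$ with $i(u)\notin\Phi^+(v)$, and let $\mu_v$ be its expectation. By \eqref{eq:sizes} and \eqref{eq:foreign},
\[
\mu_v\le2\cdot48^2\cdot72\,d_I(v)/R\le4\cdot10^5\,d_I(v)/R.
\]
Since $Y_v$ is a sum of independent indicators, the expectation of $2^{Y_v}$ is at most $e^{\mu_v}\le2^{2\mu_v}$. Therefore the event $Y_v\ge2\mu_v+2T$ has probability at most $2^{-2T}\le\Delta^{-4}$. It depends only on the choices made in $N(v)$, so it is mutually independent of all but at most $\Delta^2-1$ of the other such events. As $e\Delta^{-2}<1$, there is an outcome with $Y_v<2\mu_v+2T$ for all $v$.

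In this outcome, the neighbors $u$ of $v$ with $i(u)\in\Phi^+(v)$ use at most $7536T$ colors of $L(v)$, by \eqref{eq:sizes}. The other neighbors in $I$ use at most $Y_v$ colors. The total is at most $7538T+8\cdot10^5\,d_I(v)/R$.
\end{proof}

We can now prove the main result. No attempt has been made to optimize the constant.

\begin{theorem}\label{thm:general}
If $H$ is a $k$-colorable graph of maximum degree at most $\Delta$, where $\Delta\ge2$, then
\[
\chi_\ell(H)\le2\cdot10^7\sqrt{k\Delta\log_2\Delta}.
\]
\end{theorem}

\begin{proof}
Put $h=\log_2\Delta\ge1$. If $\Delta\le kh$, then $\chi_\ell(H)\le\Delta+1\le2\sqrt{k\Delta h}$. So assume that $\Delta>kh$, and take
\[
R=\Bigl\lceil\sqrt{\Delta/(kh)}\,\Bigr\rceil,\qquad T=\lceil(R+1)h\rceil,\qquad\ell=\bigl\lceil10^6(kT+\Delta/R)\bigr\rceil.
\]
Then $R\le2\sqrt{\Delta/(kh)}$ and $T\le3Rh$. Thus $kT+\Delta/R\le7\sqrt{k\Delta h}$, and it suffices to show that $H$ is $2\ell$-choosable.

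Let lists $L(v)$ of size $2\ell$ be given, and partition $V(H)$ into independent sets $I_1,\ldots,I_k$. We color these sets in order, each by Lemma~\ref{lem:class}. When we reach $I_j$, let $A(u)$, for $u\in I_j$, consist of the colors of $L(u)$ not yet used on a neighbor of $u$. For all other vertices let $A(v)=L(v)$. By the earlier applications of the lemma, each $u\in I_j$ has lost at most
\[
\sum_{j'<j}10^6\Bigl(T+\frac{d_{I_{j'}}(u)}R\Bigr)\le10^6\Bigl(kT+\frac\Delta R\Bigr)\le\ell
\]
colors. So $|A(u)|\ge\ell$, and the lemma applies to $I_j$. The resulting coloring is proper.
\end{proof}

\begin{corollary}\label{cor:bip}
Every bipartite graph of maximum degree $\Delta\ge2$ has list chromatic number $O(\sqrt{\Delta\log\Delta})$.
\end{corollary}

\begin{theorem}\label{thm:square}
If $G$ is any graph and $k=\chi(G^2)\ge2$, then
\[
\chi_\ell(G^2)\le3\cdot10^7\,k^{3/2}\sqrt{\log_2k}.
\]
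\end{theorem}

\begin{proof}
Closed neighborhoods in $G$ are cliques in $G^2$, so $\Delta(G)<k$ and $\Delta(G^2)\le\Delta(G)^2<k^2$. Apply Theorem~\ref{thm:general} with $\Delta=k^2$.
\end{proof}

\begin{remark}\rm
Let $G^p$ be the $p$th power of $G$, where $p\ge2$, and let $k=\chi(G^p)\ge2$. Balls of radius $\lfloor p/2\rfloor$ in $G$ are cliques in $G^p$. Hence $\Delta(G^p)<k^2$ for even $p$ and $\Delta(G^p)<k^3$ for odd $p$, which gives the bounds $k^2$ and $k^3$ on $\chi_\ell(G^p)$ in \cite{KPRY}. Theorem~\ref{thm:general} improves them to $O(k^{3/2}\sqrt{\log k})$ and $O(k^2\sqrt{\log k})$, respectively.
\end{remark}

\section{Further Discussion}

Hasanvand \cite{Has} conjectured that, for some constant $c$, the square of a bipartite graph $G$ is chromatic-choosable whenever $\chi(G^2)\ge\frac12\Delta(G^2)+c$. Construction~\ref{con:three} shows that no such $c$ exists. Take $d$ large, and let $G'$ be the disjoint union of that graph and a star on $q$ vertices. Then $\chi(G'^2)=q$ by Lemma~\ref{lem:chi}, and $\chi_\ell(G'^2)>q$ by Lemma~\ref{lem:notq}. On the other hand $\Delta(G'^2)\le4t+2$, so $\chi(G'^2)-\frac12\Delta(G'^2)\ge2g-1$, which is unbounded.

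Let $f(k)$ be the maximum of $\chi_\ell(G^2)$ over all graphs with $\chi(G^2)\le k$, and let $f_{\rm bip}(k)$ be the same maximum over bipartite graphs. Theorems~\ref{thm:large} and~\ref{thm:square} give
\[
(1-o(1))k\ln k\le f_{\rm bip}(k)\le f(k)=O\bigl(k^{3/2}\sqrt{\log k}\,\bigr).
\]
We have not been able to close this interval. We expect the lower bound to be the truth, which would also answer Noel's second question.

\begin{question}
Is $f(k)=(1+o(1))k\ln k$?
\end{question}

The exponent $3/2$ comes from balancing the terms $T$ and $d_I(v)/R$ in Lemma~\ref{lem:class}. A positive answer to the next question would give $f(k)=k(\log k)^{O(1)}$ by the proof of Theorem~\ref{thm:general}. It would also give a polylogarithmic bound in Corollary~\ref{cor:bip}. By \cite{YY}, the constant $C$ would have to be at least $2$.

\begin{question}
Is there a constant $C$ such that Lemma~\ref{lem:class} holds with the bound $O((\log\Delta)^C)$?
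\end{question}

Finally, we do not know the largest possible gap in the setting of Theorem~\ref{thm:three}.

\begin{question}
Let $G$ be bipartite, with all degrees in one partite set at most $3$, and let $k=\chi(G^2)$. Is $\chi_\ell(G^2)-k\le k^{1/2+o(1)}$?
\end{question}

\end{document}
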